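\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{Reidemeister moves and the representativity of unknot diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K10; Secondary 57M15}
\keywords{hard unknot, Reidemeister move, flype, Seifert circle, representativity}

\begin{abstract}
First, we show that untangling the trivial knot can require linearly many extra crossings. Namely, there is $\varepsilon>0$ such that, for every large $n$, the trivial knot has a diagram with $n$ crossings which cannot be untangled by Reidemeister moves without passing through a diagram with more than $(1+\varepsilon)n$ crossings.

Next, we show that every knot has diagrams which are equally hard to simplify. A linear bound persists if flypes, and arbitrary isotopies of tangles with a bounded number of strings and at most two thirds of the crossings, are allowed as single moves.

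The proof places the diagram on a four-holed sphere with high representativity, and recovers such a surface after each move.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Any two diagrams of a knot are connected by Reidemeister moves, but a diagram sometimes has to become more complicated before it can become simpler. This paper is about how much more complicated it has to become.

Subsection \ref{sub1} contains the result for the trivial knot, and subsection \ref{sub2} extends it to all knots and to larger moves. In subsection \ref{sub3} we explain the method and its relation to earlier work.

\subsection{Extra crossings for the trivial knot}\label{sub1}

Diagrams are drawn on $S^2$, so our lower bounds also hold in the plane. Let $c(D)$ be the number of crossings of a diagram $D$. If $D$ represents the trivial knot, its number of {\em extra crossings} is
\[
m(D)=\min\max_i\,\bigl(c(D_i)-c(D)\bigr),
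\]
where the minimum is over all sequences $D=D_0,D_1,\ldots$ of Reidemeister moves which end at the diagram without crossings.

Diagrams with $m(D)>0$ go back to Goeritz \cite{G}, and Dynnikov's work \cite{D} gives $m(D)=O(c(D)^2)$. As far as we know, the best published lower bound is $m(D)\ge3$, verified by computer for three diagrams by Burton et al.\ \cite{BC}. Kauffman and Lambropoulou \cite{KL} stated that the ratio $(c(D)+m(D))/c(D)$, which they call the {\em recalcitrance}, is unbounded. As is pointed out in \cite{BC}, their argument concerns the number of moves instead. Lunel, de Mesmay and Spreer record the unboundedness of $m(D)$ as a folklore conjecture \cite[Conjecture 1.1]{LMS}. As a step towards it, they construct $n$-crossing diagrams of split links, with knotted components, which need on the order of $\sqrt n$ extra crossings to be split.

We prove the conjecture with a linear bound.

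\begin{theorem}\label{main}
There exists $\varepsilon>0$ such that, for every sufficiently large $n$, the trivial knot has a diagram $D$ with
\[
c(D)=n\quad\text{and}\quad m(D)>\varepsilon n.
\]
\end{theorem}

Thus there are arbitrarily large diagrams with recalcitrance greater than $1+\varepsilon$. We have not computed $\varepsilon$.

\subsection{Moves on tangles with few strings}\label{sub2}

Let $U\subset S^2$ be a disk whose boundary meets $D$ transversely in at most $2k$ points, none of them a crossing. Suppose that $U$ contains at most two thirds of the crossings of $D$. A {\em $k$-string move} replaces $D\cap U$ by any other diagram of the same tangle, up to isotopy fixing the boundary. Crossings which appear only during this isotopy are not counted. Some restriction on the size of $U$ is needed, since the whole knot fits in a one-string tangle. A Reidemeister move on a diagram with at least five crossings is a $3$-string move.

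\begin{theorem}\label{main2}
For every $k$ there exists $\varepsilon_k>0$ with the following property. For any knot $K$ there is a constant $C=C(K,k)$ such that, for every $n\ge C$, the knot $K$ has a diagram $D$ with $n$ crossings which satisfies the following. If $D=D_0,D_1,\ldots,D_N$ is a sequence of $k$-string moves and $c(D_i)\le(1+\varepsilon_k)n$ for all $i$, then
\[
c(D_i)\ge n-C\quad\text{for all }i.
\]
\end{theorem}

Consequences for flypes and for random simplification are given in Section \ref{applications}.

\subsection{The representativity of a diagram}\label{sub3}

Ozawa \cite{O} bounds the bridge number from below by placing a knot on a closed surface so that the boundary of every compressing disk meets the knot many times. The least number of such intersections is the {\em representativity}. A sphere which meets the knot in fewer points can meet the surface only inessentially, whereas a sweep-out by spheres has to be essential at some moment. The same principle underlies Pardon's bound on distortion \cite{P}, and it is the obstruction used in \cite{LM} and \cite{LMS}.

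No closed surface can play this role for the trivial knot, whose bridge number is one. One step of our proof, the treatment of $k$-string moves, applies the first half of the principle of \cite{O} to a surface which belongs to the diagram. It is a four-holed sphere $\Sigma\subset S^2$, and following Robertson and Vitray \cite{RV} we put
\[
r(\Sigma,D)=\min_{\gamma}|\gamma\cap D|,
\]
where $\gamma$ ranges over the simple loops in $\Sigma$ which avoid the crossings and bound no disk in $\Sigma$. If $r(\Sigma,D)>2k$, then the boundary of a $k$-string move cannot be essential in $\Sigma$. We show that, as long as few crossings have been added, each boundary circle of $\Sigma$ can be chosen in many disjoint ways. Together these facts let the surface survive every move, while a small diagram has no such surface.

Each hole of $\Sigma$ contains a long braid drawn on a tube. The braids cancel in pairs, but the arcs between them are looped over the other tubes. Obstructing the cancellation of two inverse braids is the pattern of Goeritz's example and of its generalizations in \cite{BC}. The reason for using tubes is the familiar fact that a surface with several long legs cannot be swept out by short connected loops; compare \cite{FK}. The main work is to show that the tubes cannot be dismantled cheaply. For this we use Bennequin's inequality and Milnor's triple linking number.

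\section{Preparations}

Fix an integer $p\ge11$ which is not divisible by $5$. From now on, the constants implied by $O(\cdot)$ depend only on $p$. We also regard a diagram as a $4$-valent graph, so that an {\em edge} is an arc between successive crossings.

\subsection{Fences}

A {\em fence} of length $\ell$ is a pure braid diagram in an annulus of the following kind. Its strands $X_t$ $(t\in\mathbb Z/2p)$ run, in cyclic order, from one boundary circle to the other through $2\ell$ concentric rows. In every second row, $X_{2i}$ and $X_{2i+1}$ make one full twist for each $i$. In the remaining rows, $X_{2i-1}$ and $X_{2i}$ do so. All the twists have the same handedness. We orient the odd strands inward and the even strands outward. Then all $4p\ell$ crossings have the same sign.

A {\em model} is a tangle diagram $T^0$ in a disk which consists of $p$ arcs $\alpha_i$ $(i\in\mathbb Z/p)$ and meets a concentric annulus in a fence, so that $\alpha_i$ comes in along $X_{2i+5}$ and goes out along $X_{2i}$. We write $\alpha(t)$ for the arc which contains $X_t$, and call $\alpha(t)$ and $\alpha(t+1)$ {\em neighbors}. The neighbors of $\alpha_i$ are $\alpha_{i\pm2}$ and $\alpha_{i\pm3}$. A sum of three numbers from $\{\pm2,\pm3\}$ is non-zero and has absolute value at most $9$. Hence:
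\begin{itemize}
\item the $2p$ pairs $\{\alpha(t),\alpha(t+1)\}$ are distinct;
\item no three arcs are mutual neighbors.
\end{itemize}
Note also that $\alpha(t-1),\alpha(t),\alpha(t+1),\alpha(t+2)$ are four different arcs.

A tangle diagram $T$ is {\em similar} to $T^0$ if it is obtained from $T^0$ by Reidemeister moves, orientation-preserving homeomorphisms of the disk, and tying or untying local knots at the ends of arcs. Its arcs inherit their names and orientations. The {\em closure} $\widehat T$ is the link diagram on $S^2$ obtained by joining the two ends of each $\alpha_i$ by a straight segment in the complementary disk, the segments being stacked in a fixed order. We use the same names for its components. The links represented by $\widehat T$ and $\widehat T^0$ differ only by local knots.

Let $\kappa$ be an upper bound for the number of crossings of $\widehat T^0$ outside the fence. A crossing of $\widehat T$ is {\em regular of type $t$} if it is between $\alpha(t)$ and $\alpha(t+1)$ and has the sign of the fence. All other crossings are {\em irregular}.

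\begin{lemma}\label{linking}
If $T$ is similar to $T^0$, then $\widehat T$ has at least $2\ell-\kappa$ regular crossings of each type.
\end{lemma}

\begin{proof}
The sum of the signs of the crossings between two components is twice their linking number, so it is the same as in $\widehat T^0$.
\end{proof}

\subsection{Counting Seifert circles}\label{seifert}

In this subsection and the next, we assume that $T$ is similar to $T^0$, that
\begin{equation}\label{near}
c(\widehat T)\le4p\ell+e,\qquad e\ge\kappa+1,
\end{equation}
and that $e/\ell$ is sufficiently small in terms of $p$. Note that $T^0$ itself satisfies (\ref{near}). ``Almost every'' means ``with $O(e)$ exceptions''. By Lemma \ref{linking}, there are $2\ell+O(e)$ regular crossings of each type and $O(e)$ irregular crossings.

For an oriented link $L$, let $x(L)$ be the minimum of $-\chi(F)$ over its Seifert surfaces $F$, which may be disconnected but have no closed components.

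\begin{theorem}[\cite{B}, \cite{Y}]\label{bennequin}
If $L$ has a diagram with $c$ crossings, writhe $w$ and $s$ Seifert circles, then
\[
|w|-s\le x(L)\le c-s.
\]
\end{theorem}

The right-hand inequality is Seifert's construction. The left-hand one is Bennequin's inequality for closed braids, combined with Yamada's theorem that any diagram can be made a closed braid without changing $w$ and $s$.

Let $S$ be a set of components of $\widehat T$. Smooth the regular crossings among them according to the orientation, and leave the other crossings as they are. Let $s_S(T)$ be the number of closed curves which result from $S$.

\begin{lemma}\label{circles}
We have $s_S(T)=s_S(T^0)+O(e)$.
\end{lemma}

\begin{proof}
Let $L=\bigcup L_i$ be the link formed by $S$, and put $y(L)=x(L)-2\sum g(L_i)$, where $g$ is the genus. For a knot $J$ we have $x(L\#J)=x(L)+2g(J)$; this is Schubert's additivity of the genus \cite{S}, whose cut-and-paste proof applies to links. So $y(L)$ is not changed by local knots, and it is the same for $T$ and $T^0$.

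Consider the diagram formed by $S$. It has $c-|w|=O(e)$. Each component has $O(e)$ self-crossings and hence genus $O(e)$. Theorem \ref{bennequin} gives $y(L)=c-s+O(e)$. Up to $O(e)$, the number $c$ is $2\ell$ times the number of pairs of neighbors in $S$. Smoothing one more crossing changes the number of curves by one, so $s=s_S(T)+O(e)$. All of this also holds for $T^0$, and the lemma follows.
\end{proof}

We apply this first to pairs and triples of components.

\begin{lemma}\label{local}
Almost every crossing $x$ of $\widehat T$ is regular and satisfies the following for each of the two components $\alpha$ through it.
\begin{enumerate}
\item Among the regular crossings of the same type as $x$, the one which follows $x$ on $\alpha$ is the one which precedes $x$ on the other component.
\item For some $t$ with $\alpha=\alpha(t)$, the types of the $21$ successive regular crossings on $\alpha$ centered at $x$ form a part of the periodic sequence
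\[
\ldots,\ t-1,\ t-1,\ t,\ t,\ t-1,\ t-1,\ t,\ t,\ \ldots.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S=\{\alpha,\beta\}$ be a pair of neighbors and $V$ the set of regular crossings between them. Let $a$ and $b$ be the permutations of $V$ which send a crossing to the next one on $\alpha$ and on $\beta$ respectively. The smoothed curves correspond to the cycles of $ba$. In the fence the two strands run in opposite directions, so $s_S(T^0)=2\ell+O(e)$. By Lemma \ref{circles}, the permutation $ba$ has $|V|-O(e)$ cycles. Hence it moves only $O(e)$ points.

(2) Let $\beta$ and $\beta'$ be two neighbors of $\alpha$, and let $S=\{\alpha,\beta,\beta'\}$. Since $\beta$ and $\beta'$ are not neighbors, the set $V$ of regular crossings among $S$ lies on $\alpha$. There it forms a cyclic word in two types. Let $\rho$ be the number of {\em runs}, that is, of maximal blocks of one type.

Let $a$ be the successor permutation of $V$ along $\alpha$, and $b$ the one along $\beta\cup\beta'$. Again $s_S(T)$ is the number of cycles of $ba$. Let $b_0$ send a crossing to the preceding one of the same type on $\alpha$. By (1), $b$ and $b_0$ differ at $O(e)$ points, so the numbers of cycles of $ba$ and $b_0a$ differ by $O(e)$. Now $b_0a$ sends the last member of each run to the last member of the preceding run, and fixes everything else. Thus
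\[
s_S(T)=|V|-\rho+O(e)=4\ell-\rho+O(e).
\]
By Lemma \ref{circles}, $\rho$ agrees with its value for $T^0$ up to $O(e)$. Therefore $\rho=2\ell+O(e)$ if the two types occur on the same strand of the fence, and $\rho=O(e)$ otherwise.

Next we show that only $O(e)$ runs have length one. Let $y\in\alpha\cap\beta$ be such a run, lying between $x,x'\in\alpha\cap\beta'$. With $O(e)$ exceptions we have $b(x')=x$. Then the arc of $\alpha$ from $x$ to $x'$ and the arc of $\beta'$ from $x'$ to $x$ form a closed curve. Its only regular crossing with $\beta$ is $y$. Two closed curves in $S^2$ cross an even number of times, so it passes through an irregular crossing. The arcs used for different $y$ do not overlap, so there are $O(e)$ such $y$. The same holds with $\beta$ and $\beta'$ exchanged.

Suppose that the two types are $t-1$ and $t$, where $\alpha=\alpha(t)$. The sum over all runs of $(\text{length}-2)$ is $|V|-2\rho=O(e)$, and the negative terms contribute $O(e)$. So almost every member of $V$ lies in a run of length two. Finally, if two successive regular crossings on $\alpha$ have types belonging to different strands, then a run ends between them in one of the words with $\rho=O(e)$. This happens at $O(e)$ places, and (2) follows.
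\end{proof}

\subsection{Rings}

A {\em clasp} is a pair of regular crossings of the same type which are joined by two edges, one from each of the two components. These edges form a simple closed curve. The rest of either component is connected and disjoint from this curve, so the four other edges at the two crossings lie on the same side of it. Thus the two components intersect there with opposite signs as curves in $S^2$. Since the signs as crossings are equal, {\em each of the two components passes under the other at exactly one crossing of a clasp}.

A {\em ring} is a simple closed curve $Z$ made of $2p$ edges $Z_t\subset\alpha(t)$ $(t\in\mathbb Z/2p)$ such that
\begin{enumerate}
\item $Z_t$ and $Z_{t+1}$ meet at a regular crossing of type $t$, called a {\em corner}, which belongs to a clasp, and
\item at each corner the two remaining edges leave on the same side of $Z$, and this side alternates from each corner to the next.
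\end{enumerate}
Arbitrarily close to a ring $Z$ there is a simple closed curve which crosses each $Z_t$ once and passes each corner on its free side. We call it a {\em level circle} of $Z$. It meets each component of $\widehat T$ in exactly two points.

\begin{lemma}\label{rings}
The diagram $\widehat T$ contains $2\ell-O(e)$ disjoint rings.
\end{lemma}

\begin{proof}
Call a crossing {\em typical} if all crossings within distance $100$ of it in the graph $\widehat T$ satisfy the conclusion of Lemma \ref{local}. Almost every crossing is typical.

Near a typical crossing, consider a stretch of $\alpha(t)$ on which the types are $t-1$ and $t$. Let ``up'' mean along the orientation if $t$ is odd, and against it if $t$ is even. By Lemma \ref{local} (1), the next crossing of type $t$ above a crossing $x$ of type $t$ is the same on $\alpha(t)$ and on $\alpha(t+1)$. We denote it by $x^+$, and the next one below by $x^-$. By Lemma \ref{local} (2), the gap between $x$ and $x^+$ on $\alpha(t)$ is either {\em short}, that is, a single edge, or contains exactly two crossings, both of type $t-1$. The two kinds of gap alternate. The same holds on $\alpha(t+1)$, with type $t+1$ in place of $t-1$.

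We claim that, for typical $x$, the gap between $x$ and $x^+$ is short on both components or on neither. Otherwise there is $y\in\{x,x^+\}$ such that the gap $(y^-,y)$ is short on $\alpha(t)$ and the gap $(y,y^+)$ is short on $\alpha(t+1)$. Take the crossings of type $t-1$ on $\alpha(t)$ just below $y^-$ and just above $y$. The two gaps between them form a closed curve $\gamma\subset\alpha(t-1)\cup\alpha(t)$. In the same way, the crossings of type $t+1$ on $\alpha(t+1)$ just below $y$ and just above $y^+$ give a closed curve $\gamma'\subset\alpha(t+1)\cup\alpha(t+2)$. The types on $\gamma$ lie in $\{t-2,t-1,t\}$, and those on $\gamma'$ lie in $\{t,t+1,t+2\}$. The crossings of type $t$ are $y^-,y$ on $\gamma$, and $y,y^+$ on $\gamma'$. So $\gamma$ and $\gamma'$ meet only at $y$, where they cross. This is impossible in $S^2$, and the claim follows.

Now let $S$ be the set of all components. Smoothing a typical crossing of type $t$ joins its two upper edges, and joins its two lower edges. By the claim, one of these pairs is the pair of edges of a clasp. The other pair leads to crossings of types $t-1$ and $t+1$. Hence a smoothed curve which passes only through typical crossings either comes from a clasp, or runs through the types in cyclic order. In the second case we call it a {\em zigzag}. The number of corners of a zigzag is a positive multiple of $2p$.

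Smoothing a fence gives one curve for each of its $2p\ell$ full twists, and one between any two successive rows. By Lemma \ref{circles},
\[
s_S(T)=2p\ell+2\ell+O(e).
\]
Of these curves, $O(e)$ pass through a crossing which is not typical, and $2p\ell+O(e)$ come from clasps. So there are $2\ell+O(e)$ zigzags. Each crossing occurs at most once as a corner of a zigzag, and there are at most $4p\ell+e$ crossings. Therefore almost every zigzag has exactly $2p$ corners. These zigzags are disjoint simple closed curves.

It remains to check condition (2) for such a zigzag $Z$. Let $x_t$ be its corner of type $t$. The corners are alternately {\em peaks}, where both edges of $Z$ go down, and {\em valleys}, where both go up. If $x_t$ is a valley, then the successive crossings upward on $\alpha(t)$ are
\[
x_{t-1}^-,\quad x_t^-,\quad x_t,\quad x_{t-1},\quad x_{t-1}^+,\quad x_t^+.
\]
If $x_t$ is a peak, the two subscripts are exchanged. So the crossings $x_t^+$ are joined by edges into a closed curve $Z^+$, and the crossings $x_t^-$ into a closed curve $Z^-$. The curves $Z^-,Z,Z^+$ are disjoint, because $x_t^-,x_t,x_t^+$ are distinct for each $t$. The two remaining edges at a peak end on $Z^+$, and those at a valley end on $Z^-$. Since peaks and valleys alternate, the Jordan curve theorem shows that $Z^+$ and $Z^-$ lie on opposite sides of $Z$. Hence $Z$ is a ring.
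\end{proof}

So far the rings might form many short tubes. The next lemma shows that most of them form a single one.

\begin{lemma}\label{nested}
There are a point $o$ and $2\ell-O(\sqrt{e\ell})$ disjoint rings in the interior of the disk of $T$, each of which encircles $o$.
\end{lemma}

\begin{proof}
Only $O(1)$ of the rings of Lemma \ref{rings} meet the segments added in the closure. We discard these and work in $T$. Put $\alpha=\alpha(5)=\alpha(0)$, $\beta=\alpha(6)$ and $\beta'=\alpha(1)$. The regular crossings of $\alpha$ with $\beta$ have type $5$, and those with $\beta'$ have type $0$. Let $I(T)$ be the number of pairs of regular undercrossings of $\alpha$ in which one of type $0$ precedes one of type $5$. In the model $\alpha$ traverses $X_5$ before $X_0$, so $I(T^0)=O(e\ell)$.

We compare $I$ with a form of Milnor's triple linking number \cite{M}. Let
\[
H=\langle u,v,\zeta\mid \zeta\text{ is central},\ vu=uv\zeta\rangle.
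\]
Label the initial Wirtinger arcs of the diagram $\beta\cup\beta'$ by $u$ and $v$ respectively, and propagate the labels by the Wirtinger relations. This can be done in exactly one way, since conjugation by a label depends only on its class modulo the center, that is, only on its component. Self-crossings do not change a label, and $\beta$ crosses $\beta'$ only $O(e)$ times. So the labels have the form $u\zeta^i$ or $v\zeta^i$ with $i=O(e)$.

Multiply in order the labels of the arcs under which $\alpha$ passes, each raised to the sign of the crossing. Write the product in its unique normal form $u^iv^j\zeta^{\mu}$. The labels define the unique homomorphism from the group of the tangle $\beta\cup\beta'$ to $H$ with the given values on the initial meridians. The product is the image of $\alpha$, with its ends joined to a base point above the diagram. Hence $\mu$ is invariant under Reidemeister moves. It is not affected by local knots either, so $\mu(T)=\mu(T^0)$.

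The product has $O(\ell)$ factors, and $O(e)$ of them come from irregular crossings. Sorting the factors gives $\mu(T)=I(T)+O(e\ell)$. The same holds for $T^0$, and so $I(T)=O(e\ell)$.

Move a point $o$ along $\alpha$. The number of regular undercrossings of type $0$ before $o$, minus the number of those of type $5$ after $o$, increases in steps of one from a non-positive to a non-negative value. Stop when both numbers are equal, say to $d$. Then $d^2\le I(T)$, so $d=O(\sqrt{e\ell})$.

For a ring $Z$, the clasp at its corner of type $5$ gives a regular undercrossing of $\alpha$ of type $5$ at most one edge away from $Z_5$. Likewise there is one of type $0$ at most one edge away from $Z_0$. So, with $O(\sqrt{e\ell})$ exceptions, $Z_5$ lies before $o$ and $Z_0$ lies after $o$. A level circle of $Z$ then meets $\alpha$ once before $o$ and once after $o$. Hence it encircles $o$, and so does $Z$.
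\end{proof}

\subsection{Frames and their representativity}

Let $D$ be a knot diagram. Let $B_1,\ldots,B_4\subset S^2$ be disjoint disks whose boundaries meet $D$ transversely away from the crossings, and let $\Sigma$ be the closure of their complement. The {\em arcs} of $D$ in a subsurface are the immersed arcs of the knot which lie over it. Homotopies of arcs in $\Sigma$ may slide the ends along $\partial\Sigma$. We call the four disks a {\em frame} for $D$ if $D$ has $4p$ arcs in $\Sigma$ and
\begin{enumerate}
\item[(F1)] $2p-1$ of them join $B_1$ to $B_2$, $2p-1$ join $B_3$ to $B_4$, one joins $B_1$ to $B_4$, and one joins $B_3$ to $B_2$;
\item[(F2)] each of them is homotopic to an embedded arc, and no two of them are homotopic.
\end{enumerate}
Then $D$ has $p$ arcs in each $B_j$.

\begin{lemma}\label{representativity}
For a frame, $r(\Sigma,D)=2p$.
\end{lemma}

\begin{proof}
Let $\gamma$ be an essential simple loop. If it cuts off one disk, then it meets all $2p$ arcs which start there, and a loop close to that disk meets $D$ in exactly $2p$ points. Suppose that there are two disks on each side. If $\gamma$ separates $B_1$ from $B_2$, then it also separates $B_3$ from $B_4$, and meets at least $4p-2$ arcs. Otherwise it cuts off a pair of pants containing $\partial B_1$ and $\partial B_2$. In a pair of pants there is only one class of embedded arcs joining two given boundary circles. By (F2), at most one arc from $B_1$ to $B_2$ misses $\gamma$. Each of the others meets it at least twice, which gives $4p-4\ge2p$ points.
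\end{proof}

We now associate four tangles with a frame. Give $\Sigma$ a hyperbolic metric with geodesic boundary, and let $\widetilde\Sigma$ be its universal cover. We call the components of $\partial\widetilde\Sigma$ {\em lines}, and the lifts of the arcs of $D$ {\em chords}. A line is {\em odd} or {\em even} according to the index of the disk over whose boundary it lies. Then
\begin{enumerate}
\item[(C)] every chord joins an odd line to an even line, and two different chords end on at most one common line.
\end{enumerate}
Indeed, two chords joining the same two lines project to homotopic arcs, and hence to the same arc. The covering transformation which takes one to the other preserves two lines, so it is trivial.

For a line $\Lambda$ over $\partial B_j$, put $\Sigma_j=\widetilde\Sigma/\operatorname{Stab}(\Lambda)$. This cover of $\Sigma$ does not depend on the choice of $\Lambda$, and it has exactly one closed boundary component. Glue $B_j$ to that component. We obtain a surface $P_j$ with a projection $\pi_j:P_j\to S^2$, and adding the ideal boundary points makes $P_j$ a closed disk. The chords which end on $\Lambda$ project to $2p$ arcs in $\Sigma_j$, which we call {\em tails}. The $p$ arcs of $D$ in $B_j$, extended by the tails, form a tangle diagram $T_j$ in $P_j$. We call it the $j$-th {\em unfolding}. By (C), its ends lie on $2p$ different boundary lines of $P_j$.

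\begin{lemma}\label{multiplicity}
Each point of the knot is covered at most twice by $T_1\sqcup\cdots\sqcup T_4$. Each crossing of $D$ is the image of at most two crossings of these tangles, and if there are two, then both are self-crossings of arcs.
\end{lemma}

\begin{proof}
An arc of $D$ in $B_j$ occurs once, in $T_j$, and so do the crossings in $B_j$. An arc in $\Sigma$ occurs as a tail once for each of its ends. Lift a crossing in $\Sigma$ to a crossing of chords $a$ and $a'$. The crossings of the unfoldings over it correspond to the lines on which both $a$ and $a'$ end. By (C), there is at most one such line unless $a=a'$.
\end{proof}

We call an annulus in $S^2$ a {\em collar} if $D$ meets it in exactly $2p$ arcs, each joining its two boundary circles. These arcs may cross in any way.

\begin{lemma}\label{change}
Let $B_j'$ be a disk disjoint from the three disks of a frame other than $B_j$. Suppose that $B_j$ and $B_j'$ are nested and that the annulus between them is a collar. Then replacing $B_j$ by $B_j'$ gives a frame. Up to homeomorphism, its unfoldings differ from the old ones only by local knots at the ends of arcs.
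\end{lemma}

\begin{proof}
One of the two four-holed spheres is the union of the other with the collar $A$. Its arcs are those of the smaller one, extended across $A$. So (F1) and (F2) are preserved.

In each of the four covers of the larger surface, the preimage of $A$ consists of infinite strips along boundary lines, together with one copy of $A$ in the $j$-th cover. That copy merely passes between the disk and the cover. Each strip contains at most one end of the unfolding, since the ends lie on different lines. So it contains at most a one-string tangle, which is a local knot.
\end{proof}

\subsection{Constructing diagrams with a frame}

\begin{lemma}\label{construction}
For any knot $K$ there are constants $\kappa$ and $n_0$, depending only on $K$ and $p$, with the following property. For every large $n$, the knot $K$ has a diagram $D^0$ with $n$ crossings and a frame such that, for some $\ell$ with $0\le n-16p\ell\le n_0$,
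\begin{enumerate}
\item each unfolding $T_j^0$ is a model whose fence has length $\ell$ and lies in $B_j$, and
\item each $\widehat T_j^0$ has at most $\kappa$ crossings outside its fence.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide $S^2$ into two disks and an annulus, and draw $2p$ parallel arcs $X_t$ across the annulus. For all $i$, join $X_{2i}$ to $X_{2i+5}$ in the first disk, and to $X_{2i-5}$ in the second. Since $5$ generates $\mathbb Z/p$, this is a single closed curve. Choose the crossings so that the diagram is descending, and hence trivial.

Insert a fence of length $\ell$ next to the first disk, and its inverse braid next to the second. The knot is still trivial. Let $B_1$ and $B_2$ be the two disks enlarged by these braids. The inverse of a fence is a fence, and renumbering by $t\mapsto-t$ in $B_2$ makes the connections there as required of a model.

Take a second copy of this diagram, with disks $B_3$ and $B_4$. Form the connected sum of the two spheres, and of the two trivial knots, at points outside the four disks, matching the ends so that (F1) holds. Then tie a fixed diagram of $K$ into one of the arcs in $\Sigma$.

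Now treat the $4p$ arcs in turn. Replace a short piece of the arc by a generic path in $\Sigma$ with the same ends, which is descending and passes over everything else. This does not change the knot type, and it can put the arc in any homotopy class joining the same two boundary circles. Any two boundary circles of $\Sigma$ are joined by infinitely many classes of embedded arcs, so we can achieve (F2).

All these choices can be made independently of $\ell$. Finally, choose $\ell$ and add fewer than $16p$ kinks so that there are exactly $n$ crossings. Outside their fences, the unfoldings range over a finite set of diagrams, which gives $\kappa$.
\end{proof}

Fix these models $T_j^0$. A frame for a diagram $D$ is {\em admissible} if
\begin{enumerate}
\item[(A1)] each unfolding $T_j$ is similar to $T_j^0$, and
\item[(A2)] each $B_j$ contains at least $p\ell$ crossings of $D$.
\end{enumerate}
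The frame of $D^0$ is admissible. Given an admissible frame, we call a crossing of $D$ {\em regular} if it is the image of a regular crossing of some $T_j$, and {\em irregular} otherwise.

\begin{lemma}\label{lower}
If $D$ has an admissible frame, then $c(D)\ge16p\ell-8p(\kappa+1)$. If moreover $c(D)\le16p\ell+e$ with $e\ge\kappa+1$, then $D$ has $O(e)$ irregular crossings and $c(\widehat T_j)\le4p\ell+O(e)$ for each $j$.
\end{lemma}

\begin{proof}
Closing a tangle adds at most one crossing for each pair of arcs. By Lemma \ref{linking}, each $T_j$ therefore has at least $2p(2\ell-\kappa-1)$ regular crossings. By Lemma \ref{multiplicity}, the regular crossings of the four unfoldings have distinct images in $D$. Their irregular crossings are mapped at most two-to-one to irregular crossings of $D$. All the assertions follow.
\end{proof}

\subsection{Finding many frames}

The rings of $T_j$ lie in a cover, where most of the diagram is not visible. We now bring them down to $D$.

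\begin{lemma}\label{many}
There is $\eta\in(0,1)$, depending only on $p$, with the following property. Suppose that $\eta\ell\ge\kappa+1$, that $D$ has an admissible frame, and that $c(D)\le16p\ell+\eta\ell$. Then $D$ contains four families $\mathcal C_1,\ldots,\mathcal C_4$, each of at least $1.9\ell$ simple closed curves. All these curves are disjoint, and each is made of $2p$ edges. For each curve $Z$ of these families there is a disk $B(Z)$, whose boundary can be taken arbitrarily close to $Z$, such that
\begin{enumerate}
\item the disks for one family are nested, each contains the curves belonging to the smaller ones, and the annulus between any two is a collar, and
\item any choice of one disk from each family is a frame satisfying {\rm (A1)}.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lower}, we can apply Lemma \ref{nested} to each $T_j$ with $e=O(\eta\ell)$. We obtain $2\ell-O(\sqrt\eta\,\ell)$ disjoint rings in $P_j$ which encircle a point $o_j$. At most $2p$ of them meet $\partial B_j$, and we discard these. We also discard those whose images pass through an irregular crossing of $D$. There are $O(\eta\ell)$ such rings, since by Lemma \ref{multiplicity} a crossing of $D$ lies on the images of at most four rings. Call the remaining rings {\em retained}. Call a crossing of $D$ {\em exceptional} if it is not the image of a corner of a retained ring. Corners have distinct images, so there are $O(\sqrt\eta\,\ell)$ exceptional crossings.

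If $\eta$ is small, then by (A2) some crossing in $B_j$ is not exceptional. So some retained ring lies in $B_j$, and $o_j\in B_j$. Hence every retained ring of $T_j$ either lies in $B_j$ or encircles it. In the latter case we call it {\em outer}. A level circle of an outer ring meets all $2p$ tails, so each tail meets the ring in exactly one edge.

\smallskip
\noindent{\em Claim.} Let $Z$ be an outer ring of $T_j$ other than the outermost one $Z^*$. If the image of the interior of an edge of $Z$ passes through a crossing $x$ of $D$, then $x$ is exceptional.
\smallskip

Write $\Sigma_j=\widetilde\Sigma/\operatorname{Stab}(\Lambda)$. The preimages $\widetilde Z$ and $\widetilde Z^*$ are properly embedded copies of $\mathbb R$. The curve $\widetilde Z^*$ and the line $\Lambda$ bound a strip $W$, which lies within bounded distance of $\Lambda$ and contains $\widetilde Z$ in its interior. Lift $x$ to a crossing $\tilde x$ in the interior of an edge of $\widetilde Z$. Let $a$ be the chord which contains this edge, and $a'$ the chord which crosses it at $\tilde x$. Then $a$ ends on $\Lambda$. The chord $a'$ does not, since the interior of an edge of $T_j$ contains no crossing of $T_j$.

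Suppose that $x$ is not exceptional. Then $a$ and $a'$ end on a common line $\Lambda'\ne\Lambda$, and $\tilde x$ lies on the preimage $\widetilde Z'$ of an outer ring in $\widetilde\Sigma/\operatorname{Stab}(\Lambda')$. This preimage is a properly embedded copy of $\mathbb R$ within bounded distance of $\Lambda'$. The lines $\Lambda$ and $\Lambda'$ have no common ideal endpoint, so $\widetilde Z'$ leaves $W$ in both directions from $\tilde x$. Hence $\widetilde Z'\cap\widetilde Z^*$ has at least two components.

On the other hand, $\widetilde Z^*$ is made of pieces of chords ending on $\Lambda$, and $\widetilde Z'$ of pieces of chords ending on $\Lambda'$. The chord $a$ joins these two lines, so one is odd and the other is even. By (C), a chord other than $a$ which ends on $\Lambda$ and a chord other than $a$ which ends on $\Lambda'$ have no line in common. A crossing between them would project to an irregular crossing of $D$, and so cannot lie on $\widetilde Z^*$. Thus $\widetilde Z'\cap\widetilde Z^*$ lies on $a$. But $a$ meets each of $\widetilde Z'$ and $\widetilde Z^*$ in a single interval of its parameter, and the intersection of two intervals is connected. This contradiction proves the claim.

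\smallskip
Discard the outermost retained ring of each $T_j$, and all rings whose images pass through an exceptional crossing. Let $\mathcal C_j$ consist of the images of the remaining rings of $T_j$. By the claim, the edges of these rings project to edges of $D$. Their corners have distinct images. So the images are disjoint simple closed curves, and each family has $2\ell-O(\sqrt\eta\,\ell)\ge1.9\ell$ members if $\eta$ is small.

Let $Z$ be a remaining ring of $T_j$, let $\lambda$ be a level circle close to it, and let $\Delta\subset P_j$ be the disk bounded by $\lambda$. Both $\Delta$ and $B_j$ meet each arc of $T_j$ in a single subarc. So $T_j$ meets the annulus between them in $2p$ arcs joining its two boundary circles. The same holds for the annulus between two such disks $\Delta$. We check that $\pi_j$ embeds $\Delta$, and that $D\cap\pi_j(\Delta)$ is the image of $T_j\cap\Delta$. This is clear if $Z\subset B_j$, so let $Z$ be outer.

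The map $\pi_j$ embeds a neighborhood of $Z$, and in its image $D$ coincides with the image of $T_j$. So $\pi_j(\lambda)$ is a simple loop in $\Sigma$ which meets $D$ in $2p$ points. It is homotopic to $\partial B_j$, so the two bound an annulus $A\subset\Sigma$. Since $\Sigma_j$ has only one closed boundary component, the preimage of $A$ has only one compact component. This is a copy of $A$, and it must be the annulus between $B_j$ and $\lambda$. Hence $\pi_j$ embeds $\Delta$. The $2p$ arcs of $T_j$ across $A$ account for all points of $D\cap\partial A$. Since $D$ is a knot diagram, $A$ contains nothing else.

We associate the disk $\pi_j(\Delta)$ with the image of $Z$. Then (1) holds. The boundary of this disk lies in $B_j$ or is parallel to $\partial B_j$ in $\Sigma$. So two disks from different families have disjoint boundaries, and neither contains the boundary of the other. Hence they are disjoint, and (2) follows from four applications of Lemma \ref{change}.
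\end{proof}

\section{Proofs of Theorems}

\begin{proof}[Proof of Theorem \ref{main2}]
Choose $p\ge11$ such that $p>k$ and $5\nmid p$. Let $\eta$ be as in Lemma \ref{many}, and put $\varepsilon_k=\eta/(32p)$. Let $D_0$ be the diagram $D^0$ of Lemma \ref{construction}. If $n$ is large, then
\[
\eta\ell\ge\kappa+1,\qquad \ell\ge5k+2,\qquad (1+\varepsilon_k)n\le16p\ell+\eta\ell.
\]
We show by induction that every $D_i$ has an admissible frame. Lemma \ref{lower} then gives $c(D_i)\ge n-n_0-8p(\kappa+1)$, which proves the theorem.

Suppose that $D_i$ has an admissible frame, and that $D_{i+1}$ is obtained by a $k$-string move in a disk $U$. Take the four families of Lemma \ref{many} for $D_i$. At most $2k$ of their curves meet $\partial U$, and we discard these. At least $1.5\ell$ curves remain in each family. For each of them, take $\partial B(Z)$ so close to $Z$ that it lies on the same side of $\partial U$ as $Z$.

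We claim that all remaining curves lie on the same side of $\partial U$. If two curves of one family were separated by $\partial U$, then $\partial U$ would meet all $2p$ arcs of a collar. This is impossible since $2k<2p$. Suppose that curves of two different families were separated. Form a frame using their two disks, and one disk from each of the other families. The loop $\partial U$ is disjoint from the boundary of the resulting surface $\Sigma$ and separates two of its boundary circles. So it is an essential loop in $\Sigma$, and Lemma \ref{representativity} gives
\[
2p=r(\Sigma,D_i)\le|\partial U\cap D_i|\le2k,
\]
a contradiction.

The remaining curves contain at least $4\cdot1.5\ell\cdot2p=12p\ell$ crossings. This is more than two thirds of $c(D_i)$. Hence they all lie outside $U$.

Let $B_j'$ be the largest of the disks belonging to the remaining curves of $\mathcal C_j$. These four disks form a frame for $D_i$ which satisfies (A1), and their boundaries are disjoint from $U$. So $U$ lies in the interior of some $B_j'$ or of the complementary surface $\Sigma'$. The move is an isotopy of the tangle over the disk $U$. It therefore preserves the homotopy classes of the arcs in $\Sigma'$, and the same disks form a frame for $D_{i+1}$.

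Each unfolding meets finitely many lifts of $U$. In each of them it consists of some of the strings of the tangle over $U$. So the unfoldings change by Reidemeister moves, and (A1) still holds. Finally, $B_j'$ contains at least $\ell$ of the remaining curves, and the move does not touch their $2p\ell$ crossings. So (A2) holds as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{main2} to the trivial knot, with $k=3$, $\varepsilon=\varepsilon_3$ and $n\ge C+5$. Consider a sequence of Reidemeister moves from $D$ in which no diagram has more than $(1+\varepsilon)n$ crossings. By induction, each diagram has at least $n-C\ge5$ crossings and the next move is a $3$-string move. So the sequence does not reach the diagram without crossings.
\end{proof}

\section{Applications to simplification procedures}\label{applications}

\subsection{Flypes}

\begin{corollary}
Theorem \ref{main} remains true if flypes are allowed as single moves.
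\end{corollary}

\begin{proof}
A flype divides a diagram into one crossing and two $2$-string tangles, and carries the crossing past one of the tangles. Carrying it past the other tangle gives the same result, up to turning the projection sphere over in $S^3$. So, after turning over some diagrams of a given sequence, we may assume that each flype acts on the tangle with fewer crossings. In a diagram with $c\ge5$ crossings, it then takes place in a disk with at most $(c+1)/2\le2c/3$ crossings. Thus it is a $2$-string move, and the proof of Theorem \ref{main} applies.
\end{proof}

\subsection{Random simplification}

One may try to untangle a diagram by applying Reidemeister moves at random, with a bias towards fewer crossings. The number of diagrams grows only exponentially, so a linear barrier is enough for the standard bottleneck argument.

\begin{corollary}
There is $z_0\in(0,1)$ with the following property. Consider a Markov chain on isotopy classes of diagrams of the trivial knot, each step of which is a Reidemeister move or does nothing. Suppose that it is reversible with respect to the weights $z^{c(E)}$ on diagrams $E$, where $0<z\le z_0$. If it starts at the $n$-crossing diagram $D$ of Theorem \ref{main}, then it untangles $D$ within $2^n$ steps with probability at most $2^{-n}$.
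\end{corollary}

\begin{proof}
By Tutte's enumeration of planar maps \cite{T}, there is a constant $A$ such that at most $A^i$ knot diagrams have at most $i$ crossings, for all $i\ge1$. Before it untangles $D$, the chain visits a diagram $E$ with $(1+\varepsilon)n<c(E)\le3n$. By reversibility, the probability of being at $E$ at a given time is at most $z^{c(E)-n}\le z^{\varepsilon n}$. So the probability in question is at most $2^nA^{3n}z^{\varepsilon n}$. It suffices to take $z_0=(4A^3)^{-1/\varepsilon}$.
\end{proof}

\section{Related problems}

\subsection{The growth of the number of extra crossings}

The largest value of $m(D)$ over diagrams with $n$ crossings is now known to be at least linear and at most quadratic in $n$. Our proof uses the fact that the diagrams stay close to minimal, so it cannot give more than a linear bound.

\begin{problem}
Is $m(D)=O(c(D))$? Equivalently, is the recalcitrance of diagrams of the trivial knot bounded?
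\end{problem}

\subsection{Rerouting overpasses}

Another common move picks up an overpass or an underpass and lays it down along a different path. Hardness with respect to such moves is studied in \cite{H}. They undo the rerouting in Lemma \ref{construction}, so our frames do not survive them.

\begin{problem}
Does Theorem \ref{main} remain true if rerouting an overpass or an underpass is allowed as a single move?
\end{problem}

\end{document}
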